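\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\C{\mathbb C}
\def\DD{\mathbb D}
\def\TT{\mathbb T}
\def\p{\partial}
\def\db{\bar\partial}
\def\dl{\partial_{\bar\lambda}}
\def\Ca{\mathcal C}
\def\wt{\widetilde}
\def\ov{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{res}

\title[Rough wave speeds in finite time]{Uniqueness and regularization in finite time for the 2+1 dimensional wave equation with a rough wave speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a wave speed $c$ in a planar disc from the Neumann-to-Dirichlet map on a finite time interval $(0,T)$. In general geometry the known solutions of this problem rest on unique continuation for the wave equation, and need at least piecewise Lipschitz coefficients. We prove that a speed which is H\"older continuous of any positive order, possibly with jumps across unknown curves, is determined in finite time among all bounded measurable speeds. H\"older continuous Riemannian metrics are determined up to isometry. There are no assumptions on geodesics. The proof gives a reconstruction formula, and for H\"older speeds a direct regularization strategy with a logarithmic convergence rate. For an arbitrary bounded measurable speed, the same formula recovers $c^{-2}$ in a weak norm up to an error $Ce^{-T^2/C}$.
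\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of the speed $c$ in
$$(\p_t^2-c(x)^2\Delta)u(t,x)=0,\qquad x\in\mathbb R^2,$$
from boundary measurements of finite duration, when $c$ is not differentiable and the measurements contain errors.

In one space dimension, Korpela, Lassas and Oksanen \cite{KLO1} obtained a direct regularization strategy from the Boundary Control method. In higher dimensions that method depends on Tataru's unique continuation theorem \cite{Tat}, whose proof differentiates the wave speed. We give a method in two dimensions that uses neither unique continuation nor controllability for the wave equation.

The idea is as follows. For large real $k$, data of duration $T$ give the boundary map of $\Delta-k^2c^{-2}$ up to an error of about $e^{-kT}$. This elliptic equation has a scattering transform $\tau(\lambda)$, defined by solutions that behave like $e^{k\lambda z}$. We can compute $\tau$ only in a disc $|\lambda|\le T/C$, so the uniqueness theorems for elliptic equations do not apply. However, as $k\to\infty$ the phases of the exponential solutions become holomorphic in $\lambda$ outside a fixed disc. If $T$ is large, the two regions overlap in an annulus, and the argument principle shows that the missing part of $\tau$ is not needed.

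The method is direct in the sense of \cite{KLO1}. It consists of linear least squares problems and linear $\db$-equations, and it requires no initial guess.

\subsection{Statement of the results}

We identify $\mathbb R^2$ with $\C$ and write $B_r=\{|z|<r\}$, $\DD=B_1$ and $\TT=\p\DD$. The Riemann map reduces any smooth bounded simply connected domain to $\DD$. For $0<C_0\le C_1$, $0<s\le1$ and $m>0$, let
\begin{align*}
\mathcal D_\infty&=\{c\in L^\infty(\DD);\ C_0\le c\le C_1\},\\
\mathcal D_{s,m}&=\{c\in\mathcal D_\infty;\ |c(x)-c(y)|\le m|x-y|^s\text{ for all }x,y\in\DD\}.
\end{align*}
For $c\in\mathcal D_\infty$, let $u^f$ solve
\begin{equation}\label{wave}
\begin{aligned}
&(\p_t^2-c^2\Delta)u=0\quad\text{in }(0,T)\times\DD,\\
&\p_\nu u=f\quad\text{on }(0,T)\times\TT,\qquad u|_{t=0}=\p_tu|_{t=0}=0,
\end{aligned}
\end{equation}
where $\nu$ is the outer normal. The Neumann-to-Dirichlet map $\Lambda f=u^f|_{(0,T)\times\TT}$ belongs to the space $Y$ of bounded operators on the real space $L^2((0,T)\times\TT)$, see Appendix A. With $X=L^\infty(\DD)$, the direct map is
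$$\mathcal A:\mathcal D_\infty\subset X\to Y,\qquad\mathcal A(c)=\Lambda.$$
Below $C_*$ is a large constant that depends only on $C_0$ and $C_1$, and
\begin{equation}\label{time}
T(s,m)=C_*\sqrt{s^{-1}\log(2+m)}.
\end{equation}
We call $c\in\mathcal D_\infty$ \emph{piecewise H\"older} if there are $s\in(0,1)$ and finitely many disjoint $C^{1,s}$ Jordan curves in $\DD$ such that $c$ is $C^s$ up to the boundary in each component of their complement.

\begin{theorem}\label{th_unique}
Let $c_1\in\mathcal D_{s,m}$ and $T\ge T(s,m)$. If $c_2\in\mathcal D_\infty$ and $\mathcal A(c_1)=\mathcal A(c_2)$, then $c_1=c_2$ almost everywhere. The same holds for a piecewise H\"older $c_1$, when $T$ exceeds a finite time that depends only on $c_1$, $C_0$ and $C_1$.
\end{theorem}

For a Riemannian metric $g$ on $\ov\DD$, we define $\Lambda_g$ by replacing $c^2\Delta$ in \eqref{wave} by $\Delta_g$, and $\p_\nu u$ by the flux $\nu\cdot\sqrt{\det g}\,g^{-1}\nabla u$.

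\begin{theorem}\label{th_metric}
For $0<s<1$ and $m>0$ there is $T<\infty$ with the following property. If $g_j\ge m^{-1}I$ and $\norm{g_j}_{C^s(\ov\DD)}\le m$ for $j=1,2$, and $\Lambda_{g_1}=\Lambda_{g_2}$, then $g_1$ is the pullback of $g_2$ by a $C^1$ diffeomorphism of $\ov\DD$ that fixes $\TT$ pointwise.
\end{theorem}

Both theorems come from a formula for the Cauchy transform of $c^{-2}$. We extend functions by zero outside their domains and write
$$\Ca f(z)=\frac1\pi\int_\C\frac{f(w)}{z-w}\,dA(w),$$
so that $\db\Ca f=f$. In \eqref{Q} we define explicit continuous maps $\mathcal Q_\alpha:Y\to C(\ov B_3)$, $0<\alpha<\alpha_0$, that depend only on $\alpha$, $T$, $C_0$ and $C_1$.

\begin{theorem}\label{th_formula}
If $c$ and $T$ satisfy the assumptions on $c_1$ and $T$ in Theorem \ref{th_unique}, then
$$\lim_{\alpha\to0}\mathcal Q_\alpha(\mathcal A(c))=\Ca(c^{-2})\quad\text{uniformly in }\ov B_3.$$
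Moreover, there is $C=C(C_0,C_1)$ such that for every $c\in\mathcal D_\infty$ and $T\ge C_*$,
$$\limsup_{\alpha\to0}\ \norm{\mathcal Q_\alpha(\mathcal A(c))-\Ca(c^{-2})}_{C(\ov B_3)}\le Ce^{-T^2/C}.$$
\end{theorem}

In particular, any two speeds in $\mathcal D_\infty$ with the same data satisfy
$$\Big|\int(c_1^{-2}-c_2^{-2})\,v\,dA\Big|\le Ce^{-T^2/C}\norm{\nabla v}_{L^1},\qquad v\in C_0^\infty(\DD).$$

For noisy data $\wt\Lambda\in Y$, which need not lie in the range of $\mathcal A$, we use the same standard notion as \cite{KLO1}.

\begin{definition}
Continuous maps $\mathcal R_\alpha:Y\to X$, $0<\alpha<\alpha_0$, form a \emph{regularization strategy} on $\mathcal D\subset\mathcal D_\infty$ if $\mathcal R_\alpha(\mathcal A(c))\to c$ as $\alpha\to0$, for all $c\in\mathcal D$. The strategy is \emph{admissible} with the parameter choice $\alpha(\epsilon)\to0$ if, for all $c\in\mathcal D$, the supremum of $\norm{\mathcal R_{\alpha(\epsilon)}\wt\Lambda-c}_X$ over $\norm{\wt\Lambda-\mathcal A(c)}_Y\le\epsilon$ tends to zero with $\epsilon$.
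\end{definition}

\begin{theorem}\label{th_reg}
Let $T\ge T(s,m)$. There is a regularization strategy on $\mathcal D_{s,m}$ that is admissible with $\alpha(\epsilon)=2\epsilon$ and satisfies
$$\sup\Big\{\norm{\mathcal R_{\alpha(\epsilon)}\wt\Lambda-c}_X:\ c\in\mathcal D_{s,m},\ \norm{\wt\Lambda-\mathcal A(c)}_Y\le\epsilon\Big\}\le C\Big(\log\frac1\epsilon\Big)^{-\kappa s^2}$$
for $0<\epsilon<\epsilon_0$. Here $\kappa>0$ is an absolute constant, and $C$ and $\epsilon_0$ depend only on $s,m,T,C_0,C_1$.
\end{theorem}

The strategy is given by \eqref{R}. The time \eqref{time} is longer than the travel time that suffices for smooth speeds, and we do not claim that it or the convergence rate is optimal. For two speeds that are both merely bounded we prove only the Gaussian estimate above. Exact uniqueness at a fixed time remains open in that case. The method is specific to two dimensions.

\subsection{Previous literature}

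The Boundary Control method is due to Belishev \cite{Bel}, and on manifolds to Belishev and Kurylev \cite{BK}. With Tataru's theorem it determines smooth coefficients in optimal time, see \cite{KKL}. The method has been extended to metrics in the Zygmund class $C^2_*$ \cite{AKKLT}, and recently by Honda and Lu \cite{HL} to Lipschitz metrics with a lower Ricci curvature bound. As pointed out in \cite{HL}, Lipschitz regularity is essentially the limit of the unique continuation argument. Piecewise smooth media are treated in \cite{KK,CHKU}. In general geometry, double logarithmic stability estimates are proved in \cite{BKL,BILL}, and \cite{FO} gives such an estimate for a potential. H\"older estimates hold under geometric assumptions, see e.g.\ \cite{SU}. Regularization in one dimension is studied in \cite{KLO1,KLO2}.

If $T=\infty$, the Laplace transform gives exact data at a fixed frequency, and bounded speeds in the plane are determined by \cite{Buk,BIY}. For smooth speeds, data on a long finite interval determine the data for all times, but the proof again uses unique continuation. We know of no earlier finite time uniqueness theorem for general H\"older speeds in more than one dimension.

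We use several known ideas. A large real Laplace parameter is applied to finite time data in Ikehata's enclosure method \cite{Ike}. The $\db$-equation in the spectral parameter goes back to Beals and Coifman \cite{BC}, and our first order system is that of Brown and Uhlmann \cite{BU}. Kenig, Silvestre and Wang \cite{KSW} used a positive solution to obtain bounds $e^{Ck}$ for nonnegative potentials of size $k^2$. Astala and P\"aiv\"arinta \cite{AP} applied the argument principle in the spectral parameter, with the whole scattering transform known. Regularization by a truncated scattering transform is due to Knudsen, Lassas, Mueller and Siltanen \cite{KLMS}. There the potential is fixed and the truncation radius tends to infinity, whereas here their ratio stays bounded. A closely related eikonal equation, and its solution for large spectral parameter, appear in the study of the semiclassical Davey--Stewartson equation by Assainova, Klein, McLaughlin and Miller \cite{AKMM}. We justify the eikonal approximation for rough coefficients with the generating pairs of Bers \cite{Bers} and a version of Minty's monotonicity argument \cite{Min}.

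\section{Computation of the scattering transform from finite time data}\label{sec2}

In this section we define the scattering transform, show that the data determine it in a disc up to an exponentially small error, and define $\mathcal Q_\alpha$.

Let $S=\p\Ca$ be the Beurling transform. It is an isometry of $L^2(\C)$, its norm on $L^p(\C)$ is at most $Cp$ for $p\ge2$, and it maps $L^\infty$ to $BMO$, see \cite{AIM}. If $U$ is a bounded $C^{1,s}$ domain and $0<s<1$, then
\begin{equation}\label{Sholder}
\norm{S(1_Uf)}_{C^s(\ov U)}+\norm{S(1_Uf)}_{C^s(\C\setminus U)}\le C\norm f_{C^s(\ov U)},
\end{equation}
where the values on $\p U$ are one-sided limits, see \cite{Vek} or \cite[Main Lemma]{MOV}. For $f$ supported in $\ov B_R$ and $p>2$, H\"older's inequality gives
\begin{equation}\label{Cauchy}
\norm{\Ca f}_\infty\le2R\norm f_\infty,\qquad\norm{\Ca f}_\infty\le C_pR^{1-2/p}\norm f_p.
\end{equation}

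To treat speeds and metrics together we work in the following setting. Let $F$ be a homeomorphism of $\C$ that is holomorphic outside $\ov\DD$ with $F(z)=z+O(1/z)$, and is a $C^{1,s_0}$ diffeomorphism from $\ov\DD$ onto $\ov D$, where $D=F(\DD)$ and $0<s_0<1$. By Koebe's theorem $D\subset B_2$. Let $\rho$ be measurable, with
$$0<\rho_{\min}\le\rho\le1\ \text{ in }D,\qquad\rho=0\ \text{ outside }D.$$
We consider $\rho\,\p_t^2u=\Delta u$ in $D$, with the Neumann data $f=|F'|(\p_\nu u)\circ F$ and the measurement $\Lambda f=u\circ F$ on $\TT$. Here $F'$ is the derivative from outside.

For \eqref{wave} we rescale time so that $C_0=1$, and take $F(z)=z$, $s_0=1/2$ and $\rho=c^{-2}$. Unless stated otherwise, constants depend only on $\rho_{\min}$, $s_0$, and the $C^{1,s_0}$ norms of $F|_{\ov\DD}$ and its inverse.

Let $k\ge2$ and $h=1/k$. Let $\phi$ solve $\Delta\phi=k^2\rho\phi$ in $D$ with $\phi=1$ on $\p D$. Then $0<\phi\le1$. We set
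$$A=h\,1_D\,\p\log\phi,\qquad q=-kA.$$

\begin{lemma}\label{lem_A}
There is a constant $K\ge1$ such that $|A|\le K$. Moreover, $\norm A_{C^{s_0}(\ov D)}\le Ck$, $A\in W^{1,4}_{loc}(D)$, and
\begin{equation}\label{riccati}
h\db A+|A|^2=\rho/4\quad\text{in }D.
\end{equation}
If $u\in H^2_{loc}(D)$ is real and $v=\phi\,\p(u/\phi)$, then
\begin{equation}\label{factor}
4(\db v-q\bar v)=(\Delta-k^2\rho)u.
\end{equation}
\end{lemma}

\begin{proof}
After dilation by $k$, the function $\phi$ solves an equation with potential bounded by one in a uniformly $C^{1,s_0}$ domain. The local $C^{1,s_0}$ estimates \cite[Section 8.11]{GT} give $|\nabla\phi|\le Ck$. Thus $\phi\ge1/2$ within distance $h/C$ of $\p D$, and the same estimates give the bounds for $A$ there. Elsewhere we combine the interior estimates with Harnack's inequality on discs of radius $h/C$. The two identities follow by differentiation, since $v=\p u+qu$.
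\end{proof}

The next lemma is the classical similarity principle \cite{Bers,Vek}.

\begin{lemma}\label{lem_vekua}
Let $q\in L^\infty(B_R)$ be arbitrary, and let $\zeta,a\in\C$. There is a unique continuous $v$ on $\C$ such that $\db v=q\bar v$ and $e^{-\zeta z}v\to a$ as $z\to\infty$. If $a\ne0$, then
\begin{equation}\label{similar}
v=a\exp\big(\zeta z+\Ca(q\bar v/v)\big).
\end{equation}
In the uniform norm, $e^{-\zeta z}v$ depends smoothly on $(\zeta,q)$.
\end{lemma}

\begin{proof}
The equation for $y=e^{-\zeta z}v$ is $y-\Ca(qe^{\ov{\zeta z}-\zeta z}\bar y)=a$. The operator on the left is a real linear compact perturbation of the identity on $C(\C\cup\{\infty\})$, and it depends smoothly on $(\zeta,q)$. For any solution, $y\exp(-\Ca(q\bar v/v))$ is entire, where we set $\bar v/v=0$ at the zeros of $v$. Hence this function equals $a$. This proves \eqref{similar} and injectivity, and the Fredholm alternative gives the rest.
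\end{proof}

We return to $q=-kA$, and write $v_a$ for the solution with $\zeta=k\lambda$. As $v_a$ is real linear in $a$, we have $v_a=a\Phi+\ov{a\Psi}$, where
\begin{equation}\label{dirac}
\db\Phi=q\Psi,\qquad\p\Psi=\bar q\Phi.
\end{equation}
The functions $\Phi$ and $\bar\Psi$ are holomorphic for $|z|>2$. We define $b(\lambda)$ and the \emph{scattering transform} $\tau(\lambda)$, both of which depend on $k$, by
$$e^{-k\lambda z}\Phi=1+\frac{kb}z+O(z^{-2}),\qquad e^{-k\lambda z}\bar\Psi=\frac{\bar\tau}z+O(z^{-2}).$$

\begin{proposition}\label{prop_dbar}
We have $|\Psi|<|\Phi|$, $|\tau|\le2$, and
\begin{equation}\label{dbar}
\dl\Phi=k\tau\bar\Psi,\qquad\dl\Psi=k\tau\bar\Phi,\qquad\dl b=|\tau|^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{similar}, $v_a$ has no zeros when $|a|=1$, so $|\Psi|\ne|\Phi|$ everywhere. Since $\Psi/\Phi\to0$ at infinity, $|\Psi|<|\Phi|$. The Schwarz lemma for $\bar\Psi/\Phi$ in $|z|>2$ gives $|\tau|\le2$.

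The pair $(y_1,y_2)=(\dl\Phi-k\tau\bar\Psi,\ \dl\Psi-k\tau\bar\Phi)$ solves \eqref{dirac}. By the expansions above, $e^{-k\lambda z}y_1$ and $e^{-k\lambda z}\bar y_2$ tend to zero at infinity. Lemma \ref{lem_vekua}, applied to $y_1\pm\bar y_2$ with the potentials $\pm q$, gives $y_1=y_2=0$. The last equation in \eqref{dbar} is the coefficient of $1/z$ in the first.
\end{proof}

Let $N:L^2(\TT)\to L^2(\TT)$ be the Neumann-to-Dirichlet map of $\Delta u=k^2\rho u$, acting on real functions, with the boundary data pulled back by $F$ as above. It is symmetric. The energy estimate and the Rellich--Ne\v cas inequalities \cite[Theorem 4.24]{McL} show that $N:L^2(\TT)\to H^1(\TT)$ is an isomorphism, and that $N$ and $N^{-1}$ are bounded by $Ck^C$.

Let $T\ge1$. We tie $k$ to the regularization parameter by
\begin{equation}\label{alpha}
\alpha=e^{-kT/2},\qquad0<\alpha<\alpha_0=e^{-T}.
\end{equation}
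For $\wt\Lambda\in Y$ and $e_k(t)=e^{kt}$ we define
\begin{equation}\label{Ntilde}
\wt Nf=\norm{e_k}_{L^2(0,T)}^{-2}\int_0^Te_k(t)\,\wt\Lambda(e_kf)(t,\cdot)\,dt,\qquad f\in L^2(\TT).
\end{equation}
By Theorem \ref{th_direct} in Appendix A there is $k_0$ such that $\norm{\wt N-N}\le\alpha$ whenever
\begin{equation}\label{noise}
k\ge k_0,\qquad\norm{\wt\Lambda-\Lambda}_Y\le\alpha/2.
\end{equation}

Let $\beta=N^{-1}1$, and let $\wt\beta$ be the minimizer of $\norm{\wt Nf-1}_{L^2}^2+\alpha^2\norm f_{L^2}^2$. For real $f\in L^2(\TT)$ and $z=e^{i\vartheta}$ we set
$$Ef=\frac{e^{-k\lambda z}}{2z}\big(f-\beta Nf-i\p_\vartheta Nf\big),$$
and we define $\wt Ef\in H^{-1}(\TT;\C)$ in the same way from $\wt\beta$ and $\wt N$. Let $\Pi$ be the projection onto the nonnegative Fourier modes, and let $\res$ denote the coefficient of $z^{-1}$. For $a\in\{1,i\}$, let $\wt f_a$ be the real minimizer of
\begin{equation}\label{tikh}
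\norm{\Pi\wt Ef-a}_{H^{-1}}^2+\alpha^2\norm f_{L^2}^2.
\end{equation}
Finally, let $\wt\tau(\lambda)$ be the point of $\ov B_2$ nearest to the complex conjugate of $\frac12\res(\wt E\wt f_1+i\wt E\wt f_i)$.

\begin{proposition}\label{prop_data}
If \eqref{noise} holds, then $|\wt\tau(\lambda)-\tau(\lambda)|\le\alpha e^{Ck(1+|\lambda|)}$.
\end{proposition}

\begin{proof}
We write $\Gamma$ for any quantity of the form $e^{Ck(1+|\lambda|)}$. Let $u$ solve $\Delta u=k^2\rho u$ with Neumann data $f$, and let $v=\phi\,\p(u/\phi)$. The outer normal of $D$ at $F(z)$ is $zF'/|F'|$, and $\phi$ has Dirichlet data $1$ and Neumann data $\beta$. Therefore
\begin{equation}\label{trace}
Ef=e^{-k\lambda z}F'\cdot v\circ F\quad\text{on }\TT.
\end{equation}

We first express $\tau$ in terms of $E$. Since $\db(v_a/\phi)=(q\bar v_a+\bar qv_a)/\phi$ is real and $D$ is simply connected, $v_a=\phi\,\p(u/\phi)$ for a real $u$ that vanishes at a chosen point. By \eqref{factor}, $\Delta u=k^2\rho u$. By Lemma \ref{lem_A} and \eqref{similar}, the Neumann data $f_a$ of $u$ satisfy $\norm{f_a}_{L^2}\le\Gamma$. By \eqref{trace}, $Ef_a$ extends holomorphically to $|z|>1$, with the expansion $a+(ab'+\ov{a\tau})/z+\cdots$, where $b'$ is independent of $a$. Thus
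\begin{equation}\label{tauformula}
\Pi Ef_a=a,\qquad\bar\tau=\tfrac12\res(Ef_1+iEf_i).
\end{equation}

Next we show that
\begin{equation}\label{stab}
|\res Ef|\le\Gamma\norm{\Pi Ef}_{H^{-1}},\qquad f\in L^2(\TT).
\end{equation}
By density we may assume that $u\in C^1(\ov D)$. Let $v^*$ be the solution in Lemma \ref{lem_vekua} with potential $-\bar q$, parameter $\zeta=-k\lambda$, and $|a|=1$. Then $\db(v^*v)$ is purely imaginary, so Green's formula in $D$ gives
$$\re\res(y\,Ef)=0,\qquad y=e^{k\lambda z}v^*\circ F.$$
The function $y$ is holomorphic in $|z|>1$ and $y(\infty)=a$. Hence
$$\re(a\res Ef)=-\re\res(y\,\Pi Ef).$$
By \eqref{similar}, the $C^{s_0}(\ov B_3)$ norm of $v^*$ is at most $\Gamma$. The integral equation for $v^*$, together with Lemma \ref{lem_A} and \eqref{Sholder}, then bounds its Lipschitz norm by $\Gamma$. So $\norm y_{H^1(\TT)}\le\Gamma$, and \eqref{stab} follows.

Comparing the minimizer $\wt\beta$ with $\beta$ gives $\norm{\wt\beta}_{L^2}\le2\norm\beta_{L^2}$ and $\norm{N(\wt\beta-\beta)}_{L^2}\le4\alpha\norm\beta_{L^2}$. By duality $\norm{\wt\beta-\beta}_{H^{-1}}\le\Gamma\alpha$. We write
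$$\wt\beta\wt Nf-\beta Nf=\wt\beta(\wt N-N)f+(\wt\beta-\beta)Nf,$$
and use $L^1\subset H^{-1}$ and $H^{-1}\cdot H^1\subset H^{-1}$ on $\TT$. This gives $\norm{\wt E-E}_{L^2\to H^{-1}}\le\Gamma\alpha$. Comparing $\wt f_a$ with $f_a$ in \eqref{tikh}, we get $\norm{\wt f_a}_{L^2}\le\Gamma$ and $\norm{\Pi E(\wt f_a-f_a)}_{H^{-1}}\le\Gamma\alpha$. The claim follows from \eqref{tauformula} and \eqref{stab}.
\end{proof}

By \eqref{alpha} we can fix a constant $C_2\ge1$ such that, if
$$L:=T/C_2\ge1$$
and \eqref{noise} holds, then
\begin{equation}\label{close}
|\wt\tau-\tau|\le e^{-100Lk}\quad\text{in }B_{8L}.
\end{equation}
For each $z$, Lemma \ref{lem_vekua} in the variable $\lambda$ gives a unique solution of
$$\dl\wt G=k\,1_{B_{6L}}\wt\tau\,\ov{\wt G},\qquad e^{-k\lambda z}\wt G(z,\lambda)\to1\ \text{ as }\lambda\to\infty.$$
We define
\begin{equation}\label{Q}
(\mathcal Q_\alpha\wt\Lambda)(z)=\frac4\pi\int_{B_{6L}}\wt\tau(\lambda)\,\frac{\ov{\wt G(z,\lambda)}}{\wt G(z,\lambda)}\,dA(\lambda).
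\end{equation}
In the original time scale this is multiplied by $C_0^{-2}$. Every step above depends continuously on its input, so $\mathcal Q_\alpha:Y\to C(\ov B_3)$ is continuous.

\section{The reconstruction formula and uniqueness}\label{sec3}

In this section we prove Theorems \ref{th_unique}, \ref{th_metric} and \ref{th_formula}. We study the phase
\begin{equation}\label{chi}
\chi_k(z,\lambda)=h\log(e^{-k\lambda z}\Phi)=-\Ca(A\Psi/\Phi).
\end{equation}
By Lemma \ref{lem_A} and Proposition \ref{prop_dbar},
\begin{equation}\label{chibounds}
|\chi_k|\le4K,\qquad|\db\chi_k|\le K1_D,\qquad|\dl\chi_k|\le|\tau|\le2.
\end{equation}
Also $\chi_k=b/z+O(z^{-2})$. Hence, if $\Theta\in C_0^\infty(\C)$ and $\psi(z,\lambda)$ is continuous and holomorphic in $\lambda$ near the support of $\Theta$, the last equation in \eqref{dbar} gives
\begin{equation}\label{mass}
\int\Theta|\tau|^2\,dA(\lambda)=-\int\dl\Theta\,\Big(\frac1{2\pi i}\oint_{|z|=3}(\chi_k-\psi)\,dz\Big)\,dA(\lambda).
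\end{equation}

The following proposition is the central step. It reduces the reconstruction to an approximation of the phase on one annulus.

\begin{proposition}\label{prop_key}
There is an absolute constant $\theta\in(0,1/3)$ with the following property. Assume that $L\ge1$ and \eqref{noise} holds. Let $\psi$ be continuous on $\ov B_3\times\{|\lambda|\ge L\}$ and holomorphic in $\lambda$, with
\begin{equation}\label{expansion}
\psi(z,\lambda)=\frac{\Ca\rho(z)}{4\lambda}+O(\lambda^{-2}),\qquad\lambda\to\infty.
\end{equation}
If $|\chi_k-\psi|\le\eta\le1$ for $|z|\le3$ and $L\le|\lambda|\le7L$, then
$$\norm{\mathcal Q_\alpha\wt\Lambda-\Ca\rho}_{C(\ov B_3)}\le CL^2(\eta+h)^\theta.$$
\end{proposition}

\begin{proof}
Let $U=\{2L<|\lambda|<6L\}$ and $\delta=L(\eta+h)^{1/3}$. By \eqref{mass}, $\int_U|\tau|^2\le CL\eta$. Using $|\tau|\le2$, \eqref{close} and \eqref{Cauchy} with $p=3$, we get
\begin{equation}\label{smallann}
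\norm{\Ca(1_Uy)}_\infty\le C\delta\quad\text{whenever }|y|\le2|\tau|+2|\wt\tau|.
\end{equation}
Here and below, Cauchy transforms of functions of $\lambda$ are taken in $\lambda$.

Fix $z\in\ov B_3$. The function $G=\Phi+\Psi$ has no zeros, and $\dl G=k\tau\bar G$. Set
\begin{align*}
\ell&=h\log(e^{-k\lambda z}G)=\chi_k+h\log(1+\Psi/\Phi),\\
\wt\ell&=h\log(e^{-k\lambda z}\wt G)=\Ca\big(1_{B_{6L}}\wt\tau\,\ov{\wt G}/\wt G\big).
\end{align*}
We have $|\im(\ell-\chi_k)|\le2h$ and $|\dl(\ell-\chi_k)|\le2|\tau|$. By \eqref{smallann}, in $U$ the function $\ell-\chi_k$ is within $C\delta$ of a holomorphic function whose imaginary part is $O(\delta)$. Hence there is a real constant $\ell_0$ such that $|\ell-\chi_k-\ell_0|\le C\delta$ for $3L\le|\lambda|\le5L$. Let
$$V=\ell-\wt\ell-\ell_0,\qquad H=\psi-\Ca\big(1_{B_{2L}}\wt\tau\,\ov{\wt G}/\wt G\big).$$
The function $H$ is holomorphic in $|\lambda|>2L$, it vanishes at infinity, and $|H|\le CL$ by the maximum principle for $\psi$. Using \eqref{smallann} again,
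\begin{equation}\label{outside}
|V-H|\le C\delta,\qquad3L\le|\lambda|\le5L.
\end{equation}

Inside the disc we use the two $\db$-equations. We have $\dl\ell=\tau\exp(-2ik\im(\ell+\lambda z))$, and similarly for $\wt\ell$. Since $\ell_0$ is real, \eqref{close} gives
$$|\dl V|\le4k|V|+e^{-100Lk}\quad\text{in }B_{6L}.$$
Thus $\dl V=y_1V+y_2$, with $|y_1|\le4k$ and $|y_2|\le e^{-100Lk}$. Let $y=\Ca(1_{B_{6L}}y_1)$, so that $|y|\le48Lk$. The function $H_0=e^{-y}V-\Ca(1_{B_{6L}}e^{-y}y_2)$ is holomorphic in $B_{6L}$, and
\begin{equation}\label{inside}
|V-e^yH_0|\le12Le^{-4Lk}\le C\delta.
\end{equation}

Let $3L\le r\le5L$. By \eqref{outside} and \eqref{inside}, $|H-e^yH_0|\le C'\delta$ on $|\lambda|=r$. Suppose that $|H|>C'\delta$ on this circle. Then $H$ and $e^yH_0$ have the same winding number along it. The winding number of $e^yH_0$ is nonnegative, since it counts the zeros of $H_0$ inside. That of $H$ is negative, since $H$ is holomorphic outside and vanishes at infinity. This contradiction shows that
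$$\min_{|\lambda|=r}|H|\le C'\delta\quad\text{for all }r\in[3L,5L].$$

We now use Beurling's projection theorem \cite[Section III.9]{GM}: the harmonic measure at $w\in\DD$ of a compact set $Z\subset\DD$ is at least that of $\{|w'|;\ w'\in Z\}$ at $-|w|$. In the variable $w=2L/\lambda$, this and the two constants theorem give $|H|\le CL(\eta+h)^\theta$ on $|\lambda|=10L$, with $\theta$ absolute. By \eqref{smallann} the same bound holds for $\psi-\wt\ell$. The coefficient of $1/\lambda$ in $\psi-\wt\ell$ is $(\Ca\rho-\mathcal Q_\alpha\wt\Lambda)(z)/4$, and Cauchy's estimate completes the proof.
\end{proof}

We turn to the approximation of $\chi_k$. For $a\in\{1,i\}$, let
$$\chi_{k,a}=h\log(e^{-k\lambda z}v_a/a)=-\Ca(A\bar v_a/v_a).$$
The two differences $\chi_{k,a}-\chi_k$ equal $h\log(1\pm\bar\Psi/\Phi)$. Thus
\begin{equation}\label{twophases}
|\im(\chi_{k,a}-\chi_k)|\le2h,\qquad0\le\max_{a\in\{1,i\}}\re(\chi_{k,a}-\chi_k)\le h.
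\end{equation}
We fix the constants
$$\gamma=\frac1{4\norm S_{L^4\to L^4}}\le\frac14,\qquad M_0=2K+4+\frac{1+K}\gamma,$$
and let $D_h=\{z\in D;\ \operatorname{dist}(z,\p D)\le2h\}$. The area of $D_h$ is at most $Ch$.

The next lemma compares $v_a$ with $e^{k\varphi}$. Its point is that no term on the right-hand side of \eqref{beltrami} grows with $k$.

\begin{lemma}\label{lem_bers}
Let $\varphi\in C^2(\C)$ satisfy $|\p\varphi|\ge M_0$ and $|\db\varphi|\le1$, and let
$$e_\varphi=\p\varphi\,\db\varphi+h\p\db\varphi-\rho/4.$$
For $a\ne0$ there is $W\in W^{1,4}_{loc}(\C)$ such that
\begin{equation}\label{Wrep}
v_a=\p\varphi\cdot\exp(k\varphi+kW+y),
\end{equation}
where $y$ is continuous and $|y|\le2$, and
\begin{equation}\label{beltrami}
|\db W|\le\gamma|\p W|+|e_\varphi|+C1_{D_h}.
\end{equation}
In any open subset of $\C\setminus\ov D$ where $\varphi$ is holomorphic, $W$ is holomorphic and $y=0$.
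\end{lemma}

\begin{proof}
Let $A_0=\Theta A$, where $\Theta\in C_0^\infty(D)$, $0\le\Theta\le1$, $\Theta=1$ in $D\setminus D_h$, and $|\nabla\Theta|\le Ck$. By \eqref{riccati}, $|h\db A_0|\le C$. We define an approximate solution of \eqref{dirac} by
$$\Phi_0=(\p\varphi-A_0)e^{k\varphi},\qquad\Psi_0=(\db\varphi-\bar A_0)e^{k\varphi}.$$
Then $|\Psi_0|\le\gamma|\Phi_0|$. The residuals $R_1=\db\Phi_0-q\Psi_0$ and $R_2=\p\Psi_0-\bar q\Phi_0$ are given by
\begin{align*}
he^{-k\varphi}R_1&=e_\varphi+\big(\rho/4-h\db A_0-A\bar A_0\big)+(A-A_0)\db\varphi,\\
he^{-k\varphi}R_2&=e_\varphi+\big(\rho/4-h\p\bar A_0-\bar AA_0\big)+(\bar A-\bar A_0)\p\varphi.
\end{align*}
By \eqref{riccati}, both right-hand sides equal $e_\varphi$ almost everywhere outside $D_h$. In $D_h$ they are bounded by $|e_\varphi|+C|\p\varphi|$.

There is a unique $w\in W^{1,4}_{loc}$ such that $v_a=w\Phi_0+\ov{w\Psi_0}$, and $w$ has no zeros because $v_a$ has none. Write $w=e^{kW}$ with $W$ continuous. The equation $\db v_a=q\bar v_a$ becomes
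$$\Phi_0\db w+\ov{\Psi_0\p w}+wR_1+\ov{wR_2}=0.$$
We divide by $kw\Phi_0$ and use $|\p\varphi-A_0|\ge|\p\varphi|/2\ge2$. This gives \eqref{beltrami}. Formula \eqref{Wrep} holds with
$$y=\log(1-A_0/\p\varphi)+\log\big(1+\ov{w\Psi_0}/(w\Phi_0)\big).$$
In an open set as in the last claim we have $A_0=\Psi_0=R_1=R_2=0$, which proves that claim.
\end{proof}

By \eqref{chibounds} the family $\chi_k$ is locally equicontinuous in $\C^2$. A locally uniform limit $\chi$ along a sequence $k\to\infty$ will be called a \emph{limit phase}. It has the form $\chi(\cdot,\lambda)=\Ca\omega(\cdot,\lambda)$, with $|\omega|\le K1_D$.

\begin{lemma}\label{lem_minty}
Let $\chi=\Ca\omega$ be a limit phase, let $\lambda\in\C$, and set $p=\lambda+S\omega$. For almost every $z$,
\begin{equation}\label{minty}
\Big|\omega-\frac\rho{4P}\Big|\le2\gamma|p-P|\quad\text{for all }P\in\C\text{ with }|P|\ge M_0.
\end{equation}
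In particular, $p\,\omega=\rho/4$ almost everywhere in the set where $|p|\ge M_0$.
\end{lemma}

\begin{proof}
The functions $\chi_{k,a}$ are bounded in $W^{1,4}_{loc}$. After passing to a subsequence, $\chi_{k,a}\to\chi^a$ locally uniformly for $a=1,i$. Fix $P$ and $r\in[0,1]$, and apply Lemma \ref{lem_bers} with $\varphi=Pz+r\bar z/(4P)$. After we add suitable constants, the resulting functions $W_k$ converge locally uniformly to $W=\lambda z+\chi^a-\varphi$. Let $J_k=|\p W_k|^2-|\db W_k|^2$ be the Jacobian of $W_k$. Squaring \eqref{beltrami} gives
\begin{equation}\label{jac}
(1-2\gamma^2)|\db W_k|^2\le2\gamma^2J_k+|r-\rho|^2+C1_{D_h}.
\end{equation}
For $\Theta\in C_0^\infty(\C)$, integration by parts gives $|\int\Theta^2J_k|\le C\norm{W_k\nabla\Theta}_2\norm{\Theta\nabla W_k}_2$. Together with \eqref{jac}, this shows that $W_k$ is bounded in $H^1_{loc}$. Thus $J_k$ converges to the Jacobian of $W$ in distributions. The left-hand side of \eqref{jac} is weakly lower semicontinuous, so
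$$|\db W|^2\le2\gamma^2|\p W|^2+|r-\rho|^2\quad\text{almost everywhere.}$$
Outside one null set, this holds for a countable dense set of pairs $(P,r)$, and then for all pairs by continuity. Taking $r=\rho(z)$ gives \eqref{minty} with $\chi^a$ in place of $\chi$.

By \eqref{twophases}, at each point $\chi$ equals $\chi^1$ or $\chi^i$. The gradients of two Sobolev functions agree almost everywhere in the set where the functions agree. Hence \eqref{minty} holds for $\chi$.
\end{proof}

The eikonal equation $\sigma(\lambda+S\sigma)=\rho/4$ has the formal solution
\begin{equation}\label{series}
\sigma=\sum_{j\ge0}\lambda^{-2j-1}\sigma_j,\qquad\sigma_0=\frac\rho4,\qquad\sigma_{j+1}=-\sum_{l=0}^j\sigma_l\,S\sigma_{j-l}.
\end{equation}
If we expand the recursion, $\sigma_j$ becomes a sum of at most $4^j$ terms, a Catalan number. Each term contains $j+1$ factors $\sigma_0$ and $j$ operators $S$. We say that $\rho$ is \emph{$\mu$-regular} if
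$$\norm{\sigma_j}_\infty+\norm{S\sigma_j}_\infty\le\mu^{2j+2},\qquad j\ge0.$$
In this case we put $L_1=2\max(\mu,M_0)$. For $|\lambda|\ge L_1$ the series converges, and
\begin{equation}\label{sigma}
|S\sigma|\le\frac{|\lambda|}3,\qquad\sigma=\frac\rho{4(\lambda+S\sigma)},\qquad|\sigma|\le1.
\end{equation}

\begin{lemma}\label{lem_regular}
If $\rho$ is piecewise H\"older in $D$, then it is $\mu$-regular, with $\mu$ depending only on the H\"older exponent, the piecewise norm of $\rho$, and the constants in \eqref{Sholder} for the pieces. If $\rho=c^{-2}$ with $c\in\mathcal D_{s,m}$, then we can take $\mu=C\sqrt{s^{-1}\log(2+m)}$, and also
\begin{equation}\label{sigmaholder}
\norm{\sigma_j}_{C^{s/2}(\ov\DD)}+\norm{S\sigma_j}_{C^{s/2}(\ov\DD)}\le(1+m)\mu^{2j+2}.
\end{equation}
\end{lemma}

\begin{proof}
The piecewise H\"older functions with given curves and a given small exponent form a Banach algebra. So the first claim follows from \eqref{Sholder}.

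For the second claim, let $[f]_r$ be the H\"older seminorm in $\DD$, where $0<r\le1/2$. We have
\begin{equation}\label{Sdisc}
\norm{S(1_\DD f)}_\infty+[S(1_\DD f)]_r\le Cr^{-1}(\norm f_\infty+[f]_r).
\end{equation}
Indeed, $S1_\DD=-z^{-2}1_{\C\setminus\DD}$. The bound for the first term follows by subtracting from $f$ its value at the point of $\ov\DD$ nearest to $z$. For the second term, let $z,z'\in\DD$ and $B=B(z,2|z-z'|)$. In the integrals for $Sf(z)$ and $Sf(z')$, subtract $f(z)$ and $f(z')$ respectively. The parts over $B$, and the part outside $B$ containing the difference of the kernels, are at most $Cr^{-1}[f]_r|z-z'|^r$. What remains is $f(z)-f(z')$ times the truncated transform of $1_\DD$. The latter is the mean of $S1_\DD$ over $B$, so it is bounded by one.

Let $r=s/(2\log(3+m))$. The norm $\norm f=\norm f_\infty+[f]_r+(1+m)^{-1}[f]_{s/2}$ is submultiplicative, and by \eqref{Sdisc} the operator $1_\DD S$ is bounded in it by $C/r$. Since $0\le\rho\le1$, we have $[\rho]_r\le[\rho]_s^{r/s}\le C$, and so $\norm\rho\le C$. Thus $\norm{\sigma_j}+\norm{1_\DD S\sigma_j}+\norm{S\sigma_j}_\infty\le(C/r)^{j+1}$.
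\end{proof}

\begin{proposition}\label{prop_phase}
Let $\chi$ be a limit phase.
\begin{enumerate}
\item[(i)] If $\rho$ is $\mu$-regular, then $\chi=\Ca\sigma$ for $|\lambda|\ge L_1$.
\item[(ii)] Let $\rho$ be arbitrary, and let $L$ exceed a large constant. There is a partial sum $\sigma^J$ of \eqref{series}, independent of $\chi$, such that $|\chi-\Ca\sigma^J|\le Ce^{-L^2/C}$ for $|\lambda|\ge L$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), take $P=\lambda+S\sigma(z,\lambda)$ in \eqref{minty}. By \eqref{sigma} and the choice of $\gamma$, we get $\norm{\omega-\sigma}_4\le\frac12\norm{\omega-\sigma}_4$.

For (ii), let $r\ge2$. We estimate each term of $\sigma_j$ by H\"older's inequality, placing every factor $\sigma_0$ in $L^{r(j+1)}$. All exponents that occur lie between $r$ and $r(j+1)$, so
\begin{equation}\label{Lp}
\norm{\sigma_j}_r+\norm{S\sigma_j}_r\le(C'r(j+1))^{j+1},
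\end{equation}
with $C'$ absolute. Let $J\ge1$ be the integer part of $L^2/(32C')$, and let $\sigma^J$ be the sum over $j<J$. For these $j$, the right-hand side of \eqref{Lp} with $r=8$ is at most $(L^2/4)^{j+1}$. Hence, for $|\lambda|\ge L$, we have $\norm{\sigma^J}_8\le L$, and the residual
$$R=\sigma^J(\lambda+S\sigma^J)-\frac\rho4=\sum_{\substack{j,l<J\\ j+l\ge J-1}}\lambda^{-2j-2l-2}\sigma_jS\sigma_l$$
satisfies $\norm R_4\le L^2J^24^{-J}$.

Let $Z$ be the union over $j<J$ of the sets $\{|S\sigma_j|>(L^2/4)^{j+1}\}$. Chebyshev's inequality and \eqref{Lp} with $r=2J/(j+1)$ give $|Z|\le J4^{-2J}$. Outside $Z$ we have $|S\sigma^J|\le|\lambda|/3$, so we may take $P=\lambda+S\sigma^J$ in \eqref{minty}. This gives
$$|\omega-\sigma^J|\le2\gamma|S(\omega-\sigma^J)|+|R|+1_Z(K+|\sigma^J|).$$
Taking $L^4$ norms and absorbing the first term, we obtain
$$\norm{\omega-\sigma^J}_4\le2\norm R_4+CL|Z|^{1/8}\le Ce^{-L^2/C}.$$
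Now (ii) follows from \eqref{Cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_formula}]
In the first case $\rho$ is $\mu$-regular by Lemma \ref{lem_regular}, and $L\ge L_1$ by the choice of $T$. All limit phases equal $\Ca\sigma$ for $|\lambda|\ge L$, so $\chi_k\to\Ca\sigma$ locally uniformly there. We apply Proposition \ref{prop_key} with $\psi=\Ca\sigma$ and $\eta\to0$. In the second case we apply it with $\psi=\Ca\sigma^J$. By Proposition \ref{prop_phase}(ii) and compactness, we can take $\eta=Ce^{-L^2/C}$ for all large $k$. Finally, recall that $L=T/C_2$.
\end{proof}

This already gives uniqueness when both speeds are regular. To remove the assumption on the second speed, we show that the reconstruction formula follows from a condition on $\tau$ alone.

\begin{proposition}\label{prop_gap}
There is a constant $C_3\ge4$ with the following property. Let $\rho$ be arbitrary, $L_1\ge1$ and $L\ge C_3L_1$. Suppose that $\tau\to0$ in $L^2_{loc}(U)$ as $k\to\infty$, where $U=\{L_1<|\lambda|<8L\}$. Then $\mathcal Q_\alpha\Lambda\to\Ca\rho$ uniformly in $\ov B_3$ as $\alpha\to0$.
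\end{proposition}

\begin{proof}
Let $\chi=\Ca\omega$ be a limit phase. By \eqref{chibounds} it is holomorphic in $\lambda\in U$. Since $|\omega|\le K1_D$, Cauchy's formula applied against test functions gives
\begin{equation}\label{laurent}
\omega=\sum_{j\in\mathbb Z}\lambda^j\omega_j(z),\qquad|\omega_j|\le K2^{-|j|}L^{-j}1_D,
\end{equation}
with convergence in $L^\infty$, locally uniformly in $U$. We will show that $\omega_j=0$ for $j\ge0$ and that $\omega_{-1}=\rho/4$. Then $\chi|_U$ extends holomorphically to $|\lambda|>L_1$ and satisfies \eqref{expansion}. Proposition \ref{prop_key} then gives the claim along the sequence that defines $\chi$. As $\chi$ is arbitrary, this suffices.

For almost every $z$, the functions $\omega(z,\cdot)$ and $p(z,\cdot)=\lambda+S\omega(z,\cdot)$ are holomorphic in $U$. We apply Lemma \ref{lem_minty} to a countable dense set of $\lambda$. By the identity theorem, for almost every $z\in D$,
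\begin{equation}\label{dichotomy}
\text{either }|p|\le M_0\text{ throughout }U,\quad\text{or }p\,\omega=\rho/4\text{ throughout }U.
\end{equation}
Let $Z\subset D$ be the set where the second alternative holds and $p(z,\cdot)$ has winding number one along $|\lambda|=L$.

\emph{Step 1: $p$ is large on $Z$.} Let $M>2M_0$ be a large constant, to be fixed below. For $z\in Z$, the function $\log(4K|p|/\rho_{\min})$ is nonnegative and harmonic in $U$. Its mean over $|\lambda|=r$ is $\log r$ plus a constant, so its mean over $|\lambda|=L$ is at least $\log(L/L_1)$. If $C_3$ is large enough in terms of $M$, Harnack's inequality gives
\begin{equation}\label{large}
|p(z,\lambda)|\ge M,\qquad z\in Z,\quad L/2\le|\lambda|\le2L.
\end{equation}

\emph{Step 2: $Z$ has full measure in $D$.} Let $\norm\cdot_*$ be the maximum norm on $|\lambda|=L$. By \eqref{laurent} and the $L^2$ bound for $S$, the mean of $\norm{S\omega(z,\cdot)}_*$ over $D$ is at most $CK$. For large $C_3$ we thus have $\norm{p-\lambda}_*<L/2$ on a subset of $D$ of positive measure. By \eqref{dichotomy}, $|Z|>0$.

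For $z\in Z$ and almost every $z'\in D\setminus Z$,
\begin{equation}\label{separated}
\norm{p(z,\cdot)-p(z',\cdot)}_*\ge M/2.
\end{equation}
Indeed, otherwise \eqref{large} would imply that $|p(z',\cdot)|>M_0$ on the circle, with winding number one, and so $z'\in Z$. Suppose that $|D\setminus Z|>0$. The set of discs contained in $D$ is connected. By the Lebesgue density theorem and continuity, there is a disc $B\subset D$ with $|B\cap Z|=|B|/2$. The mean over $B\times B$ of the left-hand side of \eqref{separated} is then at least $M/4$. But this mean is at most $C\sum_jL^j\norm{S\omega_j}_{BMO}\le CK$. For large $M$ this is a contradiction.

\emph{Step 3: the nonnegative powers vanish.} Let $\mathcal H$ be the space $H^1$ of the circle $|\lambda|=L$, parametrized by angle. It is a Hilbert space, and multiplication is bounded in it. Let $\Pi$ be the projection onto the nonnegative powers of $\lambda$, and put $\omega_+=\Pi\omega$. We claim that for $z\in Z$,
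\begin{equation}\label{contraction}
\norm{\omega_+(z,\cdot)}_{\mathcal H}\le CM^{-2}\norm{S\omega_+(z,\cdot)}_{\mathcal H},
\end{equation}
with $C$ absolute. By \eqref{large} and Cauchy's estimate, $\norm{1/p}_{\mathcal H}\le C/M$. Hence $\norm{\omega_+}_{\mathcal H}\le C/M$. This proves \eqref{contraction} if $\norm{S\omega_+}_{\mathcal H}\ge\delta_0M$, where $\delta_0$ is a small absolute constant.

In the opposite case, $p_0=p-S\omega_+$ also has winding number one along $|\lambda|=L$. It is holomorphic in $|\lambda|>L_1$, with a simple pole at infinity, so it has no zeros in $|\lambda|\ge L$. Therefore $\Pi(1/p_0)=0$, and
$$\omega_+=\frac\rho4\,\Pi\Big(\frac1p-\frac1{p_0}\Big)=-\frac\rho4\,\Pi\sum_{l\ge1}\frac{(S\omega_+)^l}{p^{l+1}}.$$
The series converges in $\mathcal H$ and gives \eqref{contraction}.

We square \eqref{contraction} and integrate over $D$. Since $S$ is an isometry of $L^2(\C;\mathcal H)$, we get $\omega_+=0$ if $M$ is large. The constant term of $p\,\omega=\rho/4$ now reads $\omega_{-1}=\rho/4$.
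\end{proof}

\begin{proof}[Proof of Theorem \ref{th_unique}]
Let $\rho_j=c_j^{-2}$, with scattering transforms $\tau_j$. By Lemma \ref{lem_regular}, $\rho_1$ is $\mu$-regular. We require $T\ge C_2C_3L_1$, where $L_1=2\max(\mu,M_0)$. For $c_1\in\mathcal D_{s,m}$ this follows from $T\ge T(s,m)$ if $C_*$ is large.

By Proposition \ref{prop_phase}(i) and \eqref{mass}, $\tau_1\to0$ in $L^2_{loc}(\{|\lambda|>L_1\})$. The two speeds have the same data, and hence the same $\wt\tau$. By \eqref{close}, $\tau_2\to0$ in $L^2_{loc}(\{L_1<|\lambda|<8L\})$. Proposition \ref{prop_gap} applies to both speeds and gives
$$\Ca\rho_1=\lim_{\alpha\to0}\mathcal Q_\alpha\Lambda=\Ca\rho_2\quad\text{in }B_3.$$
Applying $\db$, we obtain $\rho_1=\rho_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_metric}]
Let $\mathfrak b$ be the Beltrami coefficient of a metric $g$ in the given class, extended by zero. By \cite{MOV}, the operator $I-\mathfrak bS$ is invertible on $C^{s/2}(\ov\DD)$, and the principal solution
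$$F=z+\Ca(I-\mathfrak bS)^{-1}\mathfrak b$$
of $\db F=\mathfrak b\,\p F$ is bi-Lipschitz. The class of metrics is compact in $C^{s/2}(\ov\DD)$, and inversion of operators is continuous. So the maps $F|_{\ov\DD}$ form a compact set of $C^{1,s/2}$ embeddings. We have $g=F^*(\rho|dz|^2)$ in $\DD$, where $\rho$ and $1/\rho$ are uniformly bounded in $C^{s/2}(\ov D)$.

After a common rescaling of time we are in the setting of Section \ref{sec2}, and $\Lambda=\Lambda_g$ by the conformal invariance of the Dirichlet integral. All constants, including $\mu$ in Lemma \ref{lem_regular}, can be chosen uniformly in the class. The definition of $\wt\tau$ does not involve $F$. Hence the proof of Theorem \ref{th_unique} applies and gives $\rho_1=\rho_2$ in $\C$, for $T$ large depending only on $s$ and $m$.

In particular $D_1=D_2$. Thus $F_2^{-1}\circ F_1$ is a conformal automorphism of $\C\setminus\ov\DD$ of the form $z+O(1/z)$, and so it is the identity there. Its restriction to $\ov\DD$ is the required diffeomorphism.
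\end{proof}

\section{Stability of the regularized problem}\label{sec4}

In this section we prove Theorem \ref{th_reg}. Proposition \ref{prop_key} already allows for noise, so it remains to find a rate in Proposition \ref{prop_phase}(i) and to regularize the differentiation. Let $c\in\mathcal D_{s,m}$ and $T\ge T(s,m)$, so that $L\ge L_1$. Constants may now depend also on $s$, $m$ and $T$.

\begin{proposition}\label{prop_rate}
We have $|\chi_k-\Ca\sigma|\le Ch^{s/4}$ for $z\in\C$ and $L\le|\lambda|\le7L$.
\end{proposition}

\begin{proof}
Fix $\Theta\in C_0^\infty(\DD)$ with $\Theta\ge0$ and $\int\Theta=1$, and let $\Theta_h(z)=h^{-2}\Theta(z/h)$. Put
$$\varphi=\lambda z+\Theta_h*\Ca\sigma.$$
By \eqref{sigma}, $|\p\varphi-\lambda|\le|\lambda|/3$ and $|\db\varphi|\le1$, so Lemma \ref{lem_bers} applies. The function $\varphi$ is holomorphic in $|z|>1+h$, and $e_\varphi=0$ there. In $1-h\le|z|\le1+h$ we have $|e_\varphi|\le C$. In $|z|<1-h$, the estimate \eqref{sigmaholder} gives
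$$|\db\varphi-\sigma|+|\p\varphi-\lambda-S\sigma|+h|\p\db\varphi|\le Ch^{s/2},$$
and so $|e_\varphi|\le Ch^{s/2}$ by the eikonal equation. Altogether $\norm{e_\varphi}_4\le Ch^{s/4}$.

Let $W$ be given by Lemma \ref{lem_bers}. It is holomorphic in $|z|>2$, and by \eqref{Wrep} it has a limit at infinity. Thus $W-W(\infty)=\Ca\db W$ and $\p W=S\db W$. Now \eqref{beltrami} yields
$$\norm{\db W}_4\le\tfrac14\norm{\db W}_4+Ch^{s/4},$$
and hence $|W-W(\infty)|\le Ch^{s/4}$. Taking logarithms in \eqref{Wrep} and comparing the values at infinity, we get
$$\chi_{k,a}=\Theta_h*\Ca\sigma+W-W(\infty)+h\log(\p\varphi/\lambda)+hy.$$
Since $\Ca\sigma$ is Lipschitz, $|\chi_{k,a}-\Ca\sigma|\le Ch^{s/4}$ for $a=1,i$. The claim follows from \eqref{twophases}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_reg}]
Let $d=h^{\theta s/8}$, with $\theta$ as in Proposition \ref{prop_key}. We define $\mathcal M_\alpha:C(\ov B_3)\to X$ by
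$$(\mathcal M_\alpha Q)(z)=-\re\int Q(w)\,(\db\Theta_d)\big(w-(1-d)z\big)\,dA(w),\qquad z\in\DD.$$
Its norm is at most $C/d$. The number $\mathcal M_\alpha(\Ca\rho)(z)$ is an average of $\rho$ over the disc $B((1-d)z,d)\subset\DD$, so it differs from $\rho(z)$ by at most $Cd^s$. Let $\mathcal W:X\to X$ be the Lipschitz map that clips a function to the interval $[C_1^{-2},C_0^{-2}]$ and then raises it to the power $-1/2$. We define the continuous map
\begin{equation}\label{R}
\mathcal R_\alpha=\mathcal W\circ\mathcal M_\alpha\circ\mathcal Q_\alpha:Y\to X.
\end{equation}

Let $\alpha=2\epsilon$ and $\norm{\wt\Lambda-\mathcal A(c)}_Y\le\epsilon$, with $\epsilon$ small. Then \eqref{noise} holds. Propositions \ref{prop_key} and \ref{prop_rate} give $\norm{\mathcal Q_\alpha\wt\Lambda-\Ca\rho}_{C(\ov B_3)}\le Ch^{\theta s/4}$. Therefore
$$\norm{\mathcal R_\alpha\wt\Lambda-c}_X\le Cd^{-1}h^{\theta s/4}+Cd^s\le Ch^{\theta s^2/8}.$$
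By \eqref{alpha}, $h=T/(2\log(1/\alpha))$. This proves the estimate with $\kappa=\theta/8$. The case $\wt\Lambda=\mathcal A(c)$ shows that $\mathcal R_\alpha$ is a regularization strategy.
\end{proof}

\section*{Appendix A: The direct problem}

We work in the setting of Section \ref{sec2}, where $\rho$ is only measurable. For smooth $f$ vanishing near $t=0$, the solution $u^f$ is the usual finite energy weak solution.

\begin{theorem}\label{th_direct}
The map $\Lambda$ extends to a bounded operator on $L^2((0,T)\times\TT)$. For $k\ge2$, $T\ge1$ and $\wt\Lambda\in Y$, the operator \eqref{Ntilde} satisfies
$$\norm{\wt N-N}_{L^2\to L^2}\le\norm{\wt\Lambda-\Lambda}_Y+C\sqrt k\,e^{-(k-1)T}.$$
\end{theorem}

\begin{proof}
For $\re\xi\ge1$, let $N(\xi)$ be the Neumann-to-Dirichlet map of $\Delta u=\xi^2\rho u$. It is holomorphic in $\xi$, and $N=N(k)$. We test the equation with $\ov{\xi u}$ and take real parts. This gives
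$$I:=\int_D|\nabla u|^2+|\xi|^2\rho|u|^2\,dA\le|\xi|\,\norm f_{L^2}\norm{N(\xi)f}_{L^2}.$$
By the trace inequality, $\norm{N(\xi)f}_{L^2}^2\le C\norm u_{L^2(D)}\norm u_{H^1(D)}\le C|\xi|^{-1}I$. Hence $\norm{N(\xi)}\le C$.

The Laplace transform turns the map from Neumann to Dirichlet data into multiplication by $N(\xi)$. By Plancherel's theorem on the line $\re\xi=1$, this map extends to a bounded causal operator $\Lambda_\infty$ on $e^tL^2(\mathbb R\times\TT)$. Its restriction to $(0,T)$ is $\Lambda$.

Let $f\in L^2(\TT)$. The Laplace transform of $\Lambda_\infty(1_{t<T}e_kf)-1_{t<T}e_kNf$ is
$$\frac{e^{(k-\xi)T}}{k-\xi}\big(N(\xi)-N(k)\big)f.$$
It is holomorphic in $\re\xi>1$, and it is $O(e^{-T\re\xi}/|\xi|)$ for fixed $k$. By the Paley--Wiener theorem, the difference vanishes for $t<T$. Hence
$$\norm{\Lambda(e_kf)-e_kNf}_{L^2((0,T)\times\TT)}=\norm{\Lambda_\infty(1_{t<0}e_kf)}_{L^2((0,T)\times\TT)}\le Ce^T\norm f_{L^2}.$$
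The estimate now follows from \eqref{Ntilde}, the Cauchy--Schwarz inequality, and $\norm{e_k}_{L^2(0,T)}^2\ge e^{2kT}/(4k)$.
\end{proof}

\end{document}
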